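\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem,hyperref}
\usepackage[utf8]{inputenc}
\setenumerate[1]{leftmargin=*,label=(\roman*)}

\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigcor}[bigthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\scal}{\operatorname{scal}}
\newcommand{\tcof}{\operatorname{tcof}}
\newcommand{\colim}{\operatorname{colim}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\inn}{\operatorname{int}}
\newcommand{\Rp}{\mathcal R^+}
\newcommand{\calA}{\mathcal A}
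\newcommand{\calC}{\mathcal C}
\newcommand{\calD}{\mathcal D}
\newcommand{\calK}{\mathcal K}
\newcommand{\calP}{\mathcal P}
\newcommand{\calQ}{\mathcal Q}
\newcommand{\calX}{\mathcal X}
\newcommand{\bM}{\mathbf M}
\newcommand{\bY}{\mathbf Y}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bh}{\mathbf h}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\hp}[1]{\mathbb{HP}^{#1}}
\newcommand{\cp}[1]{\mathbb{CP}^{#1}}
\newcommand{\rp}[1]{\mathbb{RP}^{#1}}

\begin{document}

\title[Manifold bundles and positive scalar curvature]{Manifold bundles and positive scalar curvature: the Gromov--Lawson--Stolz theorem in families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Fiber bundles, positive scalar curvature, family index, diffeomorphism groups, cobordism categories.}
\subjclass[2020]{53C21, 55N22, 57R22, 57R90, 58D05, 58D17.}

\begin{abstract}
We determine which bundles of simply connected manifolds admit a fiberwise metric of positive scalar curvature, provided that the dimension $d$ of the fiber exceeds that of the base by at least $8\log_3d+22$. If the vertical tangent bundle is $\Spin$, the only obstruction is the family index of the Dirac operator in real $K$-theory. For oriented bundles with non-$\Spin$ fibers there is no obstruction. The result is integral, and over the $k$-sphere it holds for $k\le d-22$.

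As an application, we compute in this range the kernel of the map on homotopy groups from the diffeomorphism group to the space of positive scalar curvature metrics. We also show that on a simply connected manifold of dimension at least $23$, such a metric is isotopic to its pullback by an orientation preserving diffeomorphism as soon as the two are concordant.

The proof is based on the positive scalar curvature cobordism category of Ebert--Randal-Williams. We use a manifold of Euler characteristic one to pass from Madsen--Tillmann spectra to ordinary cobordism.
\end{abstract}

\maketitle

\section{Introduction}

\noindent Let $M$ be a closed simply connected manifold of dimension $d$ and let $E\to X$ be a smooth $M$-bundle over a finite connected CW-complex. When can the fibers be equipped with metrics of positive scalar curvature (psc) which depend continuously on the point of $X$? Such a \emph{fiberwise psc metric} is a section of the associated bundle $\Rp(E)\to X$, whose fiber is the space $\Rp(M)$ of psc metrics.

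If $X$ is a point and $d\ge5$, the answer is due to Gromov--Lawson \cite{GL80} and Stolz \cite{Sto92}: $M$ admits a psc metric unless it is $\Spin$ and the index $\alpha(M)\in KO_d$ of its Dirac operator is nonzero. For general $X$, a $\Spin$-structure on the vertical tangent bundle $T_vE$ gives a family index $\ind(E)\in KO^{-d}(X)$, which vanishes if there is a fiberwise psc metric. Our main result says that this is again the only obstruction. We call $X$ \emph{small for $d$} if
\[\dim X\le d-8\log_3d-22\qquad\text{or}\qquad X=S^k\text{ with }1\le k\le d-22.\]

\begin{bigthm}\label{thm:main}
Let $M^d$ be closed and simply connected, let $X$ be small for $d$ and let $E\to X$ be a smooth $M$-bundle.
\begin{enumerate}
\item If $T_vE$ has a $\Spin$-structure, the following are equivalent:
\begin{enumerate}[label=(\alph*)]
\item $\ind(E)=0\in KO^{-d}(X)$.
\item $E$ admits a fiberwise psc metric.
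\item $\Rp(M)\ne\emptyset$ and $\Rp(E)\to X$ is fiber homotopy trivial.
\end{enumerate}
\item If $T_vE$ is oriented and $M$ is not $\Spin$, then \textup{(b)} and \textup{(c)} always hold.
\end{enumerate}
\end{bigthm}

\begin{rem}
\begin{enumerate}
\item By (c), every psc metric on a single fiber extends to a fiberwise psc metric if the obstruction vanishes.
\item We do not know whether a bound on $\dim X$ is necessary. Ours is asymptotic to $d$, and the proof makes no use of pseudoisotopy theory.
\item The bound disappears after stabilization. Let $J$ be a simply connected $\Spin$-manifold of dimension $8$ with $\hat A(J)=1$. Taking the product with $J$ multiplies the index by the Bott class. Hence, for \emph{every} finite $X$ and every $E$ with simply connected fibers and $T_vE$ $\Spin$, we have $\ind(E)=0$ if and only if $E\times J^n\to X$ admits a fiberwise psc metric for large $n$.
\end{enumerate}
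\end{rem}

\subsection{Bundles over spheres and the orbit map}
Let $\Diff^+(M)$ be the group of orientation preserving diffeomorphisms and let $\Diff(M,D)$ be the subgroup fixing an embedded disk. An element $\xi$ of the $(k-1)$-st homotopy group of either group defines a bundle $E_\xi\to S^k$. A metric $g\in\Rp(M)$ defines the orbit map $\sigma_g(f)=f^*g$.

If $M$ is $\Spin$, Hitchin \cite{Hit74} observed that $\alpha(E_\xi)\neq0$ forces $(\sigma_g)_*\xi$ to be nontrivial. Such bundles have been constructed in \cite{Hit74,HSS14,CSS18,KKRW21}. Frenck \cite{Fre21} showed that, for $d+k$ divisible by $4$ and $k$ in his unblocking range (roughly $k\le d/3$), there is one with $\hat A(E_\xi)\ne0$ if and only if $M$ has a nonzero rational Pontryagin class. The next result shows that the orbit map carries no further information.

\begin{bigcor}\label{cor:orbit}
Let $M^d$ be closed and simply connected, let $g\in\Rp(M)$ and let $1\le k\le d-22$.
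\begin{enumerate}
\item If $M$ is $\Spin$, then $\xi,\xi'\in\pi_{k-1}(\Diff(M,D))$ have the same image in $\pi_{k-1}(\Rp(M),g)$ if and only if $\alpha(E_\xi)=\alpha(E_{\xi'})\in KO_{d+k}$.
\item If $M$ is not $\Spin$, then $\pi_{k-1}(\Diff^+(M))\to\pi_{k-1}(\Rp(M),g)$ is trivial.
\end{enumerate}
\end{bigcor}

\noindent So the image in (i) is trivial for $d+k\equiv3,5,6,7\;(8)$ and has at most two elements for $d+k\equiv1,2\;(8)$. If $d+k\equiv 0\;(4)$ and $k$ also lies in the unblocking range, then by \cite{Fre21} the image is a copy of $\bbZ$ if $M$ has a nonzero rational Pontryagin class, and it is trivial otherwise.

The case $k=1$ answers the question whether concordance implies isotopy for metrics in the same orbit. Let $T_f$ denote the mapping torus of $f$.

\begin{bigcor}\label{cor:isotopy}
Let $M$ be closed and simply connected of dimension $d\ge23$. For $g\in\Rp(M)$ and $f\in\Diff^+(M)$, the following are equivalent:
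\begin{enumerate}
\item $f^*g$ is isotopic to $g$ through psc metrics.
\item $f^*g$ is concordant to $g$.
\item $M$ is not $\Spin$, or $M$ is $\Spin$ and $\alpha(T_f)=0$.
\end{enumerate}
\end{bigcor}

\subsection{Earlier rigidity results}
The closest earlier results are the following. Frenck \cite{Fre22} proved that the action of a mapping class on $\Rp(M)$ depends only on the cobordism class of its mapping torus. Ebert--Randal-Williams \cite{ERW22}, building on their work with Botvinnik \cite{BERW17}, proved that the action of the diffeomorphism group factors through a Madsen--Tillmann spectrum, under connectivity hypotheses. They deduced that the orbit map has finite image on homotopy groups if the rational Pontryagin classes vanish; see also \cite[Section 4]{Fre21}. These factorizations leave open which classes act trivially. Ebert--Wiemeler \cite{EW24} used the cobordism theory of projective plane bundles to show that $\Rp(M)\simeq\Rp(S^d)$ for simply connected $\Spin$-manifolds with psc metrics. Recently, Li \cite{Li26} showed that the kernel of $\alpha$ in rational String cobordism is spanned by certain Cayley plane bundles with fiberwise psc metrics.

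\subsection{Outline of the argument}
Let $\bM$ be the cobordism spectrum $M\!\Spin$ or $M\!\SO$. It is the colimit of the shifted Madsen--Tillmann spectra $\bM(d)$, and $E$ defines a cohomology class $[E]$ of $X$ with coefficients in $\bM(d)$. In Section~\ref{sec:criterion} we deduce from \cite{ERW22} that it suffices to lift this class, up to a constant, to a psc cobordism category.

Stolz's theorem suggests representing $[E]$ by an $\hp2$-bundle over a family of $(d-8)$-manifolds. However, his theorem concerns $\bM$ and not $\bM(d)$. The base of the resulting $\hp2$-bundle need not define a class in $\bM(d-8)$, and $\bM(d)\to\bM$ is not injective on homotopy groups.

Both problems are solved by the manifold $F=\hp2\#(S^3\times S^5)$. It has a psc metric, so multiples of $F$ lift. It has Euler characteristic $1$, and this implies that $\bM(d)$ and $\bM$ become equivalent up to degree about $2d$ after dividing by $F$. So we divide by $F$ and by $\hp2$-bundles simultaneously. This is possible because the two ways of producing psc metrics are compatible on products.

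At odd primes we use logarithmically many copies of $\hp2$ to kill $v_2,v_3,\dots$, and in the non-$\Spin$ case we replace $\hp2$ by $\cp2$. The resulting cube of cobordism categories is constructed in Section~\ref{sec:cube} and analyzed in Section~\ref{sec:homotopy}. It is a parametrized relative of the use of Baas--Sullivan singularities by Jung and F\"uhring \cite{Fuh13}.

\section{Preliminaries}\label{sec:prelim}

\noindent We treat both parts of Theorem~\ref{thm:main} at once. Let $(G,\bh)$ be $(\Spin,ko)$ or $(\SO,H\bbZ)$, let $\bM=MG$ and let $u\colon\bM\to\bh$ be the Atiyah--Bott--Shapiro orientation or the Thom class. This is a map of $E_\infty$-rings; see \cite{Joa04} for the first case. In both parts of the theorem, the tangential map $M\to BG$ is $2$-connected.

Equivalences of spaces are weak homotopy equivalences, and all colimits are homotopy colimits. We regard topological categories as $\infty$-categories.

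\subsection{Stable metrics}
For a cobordism $W\colon N_0\leadsto N_1$ and $g_i\in\Rp(N_i)$, let $\Rp(W)_{g_0,g_1}$ be the space of psc metrics which equal $g_i+dt^2$ near $N_i$. Fixing the length of the collars and gluing on cylinders give equivalences (cf.\ \cite[Section 2]{BERW17}).

We need the surgery theorem of Chernysh \cite{Che04} (see also \cite{Wal13,EF21}), in the version for submanifolds with boundary from \cite[Section 2]{ERW19}. Recall that a \emph{torpedo metric} is a rotationally symmetric psc metric on a disk which is a round cylinder near the boundary and has a concave warping function.

\begin{thm}\label{thm:chernysh}
Let $Z$ be compact and let $Z\times D^q\subset W$ be an embedding of codimension zero which meets $\partial W$ in $\partial Z\times D^q$, compatibly with collars. Assume $q\ge3$. Let $g_Z$ be a collared metric and $g_{\mathrm{tor}}$ a torpedo metric such that $g_Z+g_{\mathrm{tor}}$ has psc and is compatible with $g_0$ and $g_1$. Then the inclusion into $\Rp(W)_{g_0,g_1}$ of the space of metrics which equal $g_Z+g_{\mathrm{tor}}$ on $Z\times D^q$ is an equivalence.
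\end{thm}

\noindent Following \cite{ERW19}, a metric $h\in\Rp(W)_{g_0,g_1}$ is \emph{right stable} if the gluing map
\[h\cup{-}\colon\Rp(V)_{g_1,g_2}\longrightarrow\Rp(W\cup V)_{g_0,g_2}\]
is an equivalence for all $V\colon N_1\leadsto N_2$ and all $g_2$. \emph{Left stable} metrics are defined symmetrically, and a metric is \emph{stable} if it is both. Right stable metrics are closed under composition. They are also closed under disjoint union, as one sees by moving incoming components of $\partial V$ to the outgoing side.

\begin{thm}[{\cite[Theorem E]{ERW19}}]\label{thm:stable}
Let $\dim W\ge6$. If $(W,N_1)$ is $2$-connected, then every $g_0\in\Rp(N_0)$ extends to a right stable metric on $W$. If $(W,N_0)$ is $2$-connected as well, then a metric on $W$ is right stable if and only if it is left stable.
\end{thm}

\subsection{Cobordism categories}
For a compact Lie group $H$, let $\calC(e;H)$ be the category of closed $(e-1)$-manifolds and $e$-dimensional cobordisms, equipped with a $G$-structure and a principal $H$-bundle. Its morphism spaces classify bundles of such cobordisms. Let $\calC^r(e;H)$ be the subcategory of those morphisms $W\colon N_0\leadsto N_1$ for which $(W,N_1)$ is $2$-connected. Both categories are symmetric monoidal under disjoint union. We write $\calC=\calC(d;1)$ and $\calC^r=\calC^r(d;1)$, and we use the following further categories.
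\begin{itemize}[leftmargin=*]
\item $\calD\subset\calC$ has as objects those $N$ for which $N\to BG$ is $2$-connected, and as morphisms the connected, simply connected cobordisms. We put $\calD^r=\calD\cap\calC^r$.
\item $\calP$ is obtained from $\calC$ by equipping objects and morphisms with psc metrics. On morphism spaces, the fiber of $\calP\to\calC$ over $W$ is $\Rp(W)_{g_0,g_1}$.
\item $\calP^r\subset\calP$ consists of the right stable metrics on morphisms of $\calC^r$. It is symmetric monoidal.
\item $\calQ$ and $\calQ^r$ are the subcategories of $\calP$ consisting of the stable metrics over $\calD$ and $\calD^r$.
\end{itemize}
Reversing the direction of all cobordisms gives categories $\calC^l$, $\calD^l$, $\calP^l$ and $\calQ^l$, to which the mirror images of all statements apply.

Let $\bM(e)$ be the Thom spectrum of $\mathbb R^e-\gamma_e$ over $BG(e)$, so that $\bM=\colim_e\bM(e)$. Whitney sum gives pairings $\bM(e)\wedge\bM(e')\to\bM(e+e')$, which are compatible with the multiplication of $\bM$. Loop spaces are based at the empty manifold.

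\begin{thm}\label{thm:categories}
Let $d,e\ge6$.
\begin{enumerate}
\item The Pontryagin--Thom construction is an equivalence of infinite loop spaces $\Omega B\calC(e;H)\simeq\Omega^{\infty+e}(BH_+\wedge\bM(e))$.
\item The maps $B\calC^r(e;H)\to B\calC(e;H)$ and $B\calD^r\to B\calD\to B\calC$ are equivalences.
\item The map $B\calQ^r\to B\calP^r$ is an equivalence.
\end{enumerate}
\end{thm}

\noindent Part (i) is due to \cite{GMTW09}; see \cite{Ngu17} for the infinite loop structure. Part (ii) is the surgery on morphisms and objects of \cite[Theorems 3.1 and 4.1]{GRW14}, in the form used in \cite{ERW22}. Part (iii) is the surgery theorem for the psc cobordism category of \cite{ERW22}. In the notation of that paper, $\calC^r=\calC^2_\theta$, $\calD=\calC_\theta^{1,1}$, $\calD^r=\calC_\theta^{2,1}$, $\calP^r=\calP_\theta^{2,\mathrm{rst}}$ and $\calQ^r=\calP_\theta^{2,1,\mathrm{st}}$.

By definition, a right stable metric is a cocartesian morphism for $\calP\to\calC$ and a left stable metric is a cartesian one. So Theorem~\ref{thm:stable} shows that $\calP^r\to\calC^r$ is a left fibration and that $\calP^l\to\calC^l$ is a right fibration.

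\begin{lem}\label{lem:localsystem}
The restriction of $\calP\to\calC$ to $\calD$ is a cocartesian fibration, classified by a local system $\Phi$ of $\infty$-categories on $B\calD$. The fiber of $B\calQ\to B\calD$ over $N$ is the maximal subgroupoid of $\Phi(N)$.
\end{lem}

\begin{proof}
Let $W$ be a morphism of $\calD$. The kernel of $\pi_2(W)\to\pi_2(BG)$ is generated by finitely many embedded $2$-spheres with trivial normal bundle. Surgery on them gives a cobordism $W'$ which is $2$-connected relative to either end. These surgeries and their inverses have codimension at least $3$. Theorem~\ref{thm:chernysh} therefore gives equivalences $\Rp(W)_{g_0,g_1}\simeq\Rp(W')_{g_0,g_1}$ which are compatible with gluing on both sides.

By Theorem~\ref{thm:stable} for $W'$, left and right stability agree on $W$, and every psc metric on either end extends to a stable metric. Hence we have a cocartesian fibration whose cocartesian morphisms are those of $\calQ$. Its transport functors are fully faithful, because these morphisms are also cartesian. They are essentially surjective, because $g_1$ can be prescribed. So they are equivalences, and both claims follow.
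\end{proof}

\section{A lifting criterion}\label{sec:criterion}

\noindent Let $d\ge7$ and let $E\to X$ be an $M$-bundle with a $G$-structure on $T_vE$, such that $M\to BG$ is $2$-connected. Its classifying map $X\to\calC(\emptyset,\emptyset)$ defines the Pontryagin--Thom class
\[[E]\in[X,\Omega B\calC]=[\Sigma^dX_+,\bM(d)].\]

\begin{dfn}
An element of $[X,\Omega B\calC]$ is \emph{positive} if it lifts to $[X,\Omega B\calP^r]$.
\end{dfn}

\begin{prop}\label{prop:criterion}
There is a nullbordant closed $d$-manifold $M_0$ with $G$-structure such that the following holds. If $[E]-[X\times M_0]$ is positive, then $\Rp(M)\neq\emptyset$ and $\Rp(E)\to X$ is fiber homotopy trivial.
\end{prop}

\noindent A closed manifold is not a morphism of $\calC^r$, and $E$ need not have a section. We therefore cut the fibers locally along hypersurfaces and show that the choice of hypersurface is contractible. Call a compact submanifold $L\subset M$ of codimension zero \emph{good} if $(M,L)$ and $(L,\partial L)$ are $3$-connected. For example, a regular neighborhood of a $3$-dimensional subcomplex $Y$ is good if $(M,Y)$ is $3$-connected.

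\begin{lem}\label{lem:good}
If $L$ is good, then $\partial L$ is an object of $\calD$, the cobordism $L\colon\emptyset\leadsto\partial L$ lies in $\calC^r$, and $M\setminus\inn L\colon\partial L\leadsto\emptyset$ lies in $\calC^l$. If $L'$ is good and $L\subset\inn L'$, then $W=L'\setminus\inn L$ lies in $\calD^r\cap\calD^l$.
\end{lem}

\begin{proof}
The map $\partial L\to M$ is $3$-connected, so $\partial L$ is an object of $\calD$. By the Seifert--van Kampen theorem, $M\setminus\inn L$ and $W$ are simply connected. So it suffices to check connectivity in homology. For $i\le2$, excision gives $H_i(M\setminus\inn L,\partial L)=H_i(M,L)=0$. The group $H_i(W,\partial L)=H_i(L',L)$ vanishes by the sequence of the triple $(M,L',L)$. Finally, $H_{i+1}(L',W)=H_{i+1}(L,\partial L)=0$, so $H_i(W,\partial L')$ vanishes by the sequence of $(L',W,\partial L')$.
\end{proof}

\noindent Let $\calK$ be the set of pairs $(U,\mathcal L)$, where $U\subset X$ is open and contractible and $\mathcal L\subset E|_U$ is a subbundle with good fibers. We write $(U,\mathcal L)<(U',\mathcal L')$ if $U\subset U'$ and $\mathcal L$ lies in the fiberwise interior of $\mathcal L'$.

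\begin{lem}\label{lem:poset}
The maps $B\calK\leftarrow\colim_{(U,\mathcal L)\in\calK}U\to X$ are equivalences.
\end{lem}

\begin{proof}
This is clear for the left map. For the right map it suffices by \cite[Theorem A.3.1]{Lur17} that the subposet $\calK_x$ of pairs with $x\in U$ is weakly contractible for each $x\in X$.

Let $Q\subset\calK_x$ be finite, and let $L_q\subset E_x$ be the submanifold given by $q\in Q$. Shrink each $L_q$ slightly along a collar to a submanifold $L'_q$, such that the boundaries are in general position and $L_q'\subset L'_{q'}$ for $q<q'$. Triangulate $E_x$ such that all $L'_q$ are subcomplexes. Let $N_\infty$ be a regular neighborhood of the $3$-skeleton of $E_x$. Going through $Q$ from the top down, choose a regular neighborhood $N_q$ of the $3$-skeleton of $L_q'$ which lies in the interiors of $L_q$, of $N_\infty$ and of all $N_{q'}$ with $q'>q$. All these submanifolds are good.

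Extend them over a small contractible neighborhood $U_0$ of $x$, using a local trivialization. Then $q\mapsto(U_0,N_q)$ is order preserving and $q>(U_0,N_q)<(U_0,N_\infty)$. So $\calK_x$ is nonempty and $BQ\to B\calK_x$ is nullhomotopic.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:criterion}]
By Lemma~\ref{lem:localsystem} and Theorem~\ref{thm:categories}, all maps in
\[B\calP^r\longleftarrow B\calQ^r\longrightarrow B\calQ\longleftarrow B\calQ^l\longrightarrow B\calP^l\]
are equivalences over $B\calC\simeq B\calD$. We identify these spaces with the total space of a single fibration $T\to B\calC$. The empty manifolds in $\calP^r$ and $\calP^l$ give two points $t_r$ and $t_l$ in the fiber over $\emptyset$.

Let $L\subset M$ be good and let $M_0$ be its double, which is nullbordant. Choose a right stable metric on $L$. Its mirror image is left stable and has the same boundary metric. So transport along the loop $[M_0]$ takes $t_r$ to $t_l$. If $[E]-[X\times M_0]$ is positive, it lifts to a family of loops in $T$ at $t_r$. It follows that transporting $t_r$ along the family of loops $[E]$ gives a map from $X$ to the fiber which is homotopic to the constant map $t_l$.

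We identify $B\calK$ with $X$ by Lemma~\ref{lem:poset}. Since the sets $U$ are contractible, Lemma~\ref{lem:good} shows that $(U,\mathcal L)\mapsto\partial\mathcal L$ defines a functor $\nu\colon\calK\to\calD^r\cap\calD^l$. The bundles $\mathcal L$ and their complements define natural transformations
\[\lambda\colon\emptyset\Rightarrow\nu\ \text{ in }\calC^r\qquad\text{and}\qquad\rho\colon\nu\Rightarrow\emptyset\ \text{ in }\calC^l.\]
The composite $\rho\circ\lambda$ is the map $X\to\calC(\emptyset,\emptyset)$ which classifies $E$. As $\calP^r\to\calC^r$ is a left fibration, $\lambda$ lifts to a transformation $\tilde\lambda\colon\emptyset\Rightarrow a$ with $a\colon\calK\to\calQ^r$. Likewise, $\rho$ lifts to $\tilde\rho\colon b\Rightarrow\emptyset$ with $b\colon\calK\to\calQ^l$.

Thus $Ba\colon X\to T$ arises by transporting $t_r$ along $\lambda$, and $Bb$ arises by transporting $t_l$ backwards along $\rho$. By the second paragraph, $Ba$ and $Bb$ are homotopic as lifts of $B\nu$.

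The morphism spaces of $\Phi$ form a local system $\Hom_\Phi$ on $T\times_{B\calD}T$. Since $\tilde\lambda$ is right stable and $\tilde\rho$ is left stable, gluing them to both ends of a cylinder is an equivalence $\Hom_\Phi(a,b)\to\Rp(E)$ of local systems on $X$. Therefore
\[\Rp(E)\simeq\Hom_\Phi(a,b)\simeq\Hom_\Phi(a,a).\]
The last system is pulled back along the nullhomotopic map $Ba\colon X\to T$, so it is trivial. Its fiber contains an identity morphism, so it is nonempty.
\end{proof}

\section{Constructing positive classes}\label{sec:cube}

\noindent If $G=\Spin$, let $K=\hp2$ and $H=PSp(3)$. If $G=\SO$, let $K=\cp2$ and let $H=PU(3)\rtimes\bbZ/2$ be its isometry group. In both cases the vertical tangent bundle of the universal $K$-bundle over $BH$ has a $G$-structure (see \cite{Sto92} for $\hp2$). The $\Spin$-manifold
\[F=\hp2\#(S^3\times S^5)\]
has a psc metric by \cite{GL80}, and $\chi(F)=3+0-2=1$.

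Fix $j\ge1$ with $d\ge8j+14$. Let $(K_0,H_0)=(F,1)$ and let $(K_i,H_i)=(K,H)$ for $1\le i\le j$. Choose invariant metrics on the $K_i$ with $\scal\ge1$. For $S\subset\{0,\dots,j\}$ we put
\[K_S=\prod_{i\in S}K_i,\qquad H_S=\prod_{i\in S}H_i,\qquad e_S=d-\dim K_S\ge6.\]
For $S'\subset S$, passing to the total space of the associated $K_{S\setminus S'}$-bundle is a symmetric monoidal functor $\calC^r(e_S;H_S)\to\calC^r(e_{S'};H_{S'})$. These functors form a cube with terminal vertex $\calC^r$. We will lift it to a cube with terminal vertex $\calP^r$.

\subsection{Connection metrics}
Let $S\neq\emptyset$ and let $W$ be a manifold with a principal $H_S$-bundle. A \emph{geometry} on $W$ is a pair $\gamma=(h,\nabla)$ of a Riemannian metric and a connection, both of product form near the boundary. The geometries form a convex set. Each of them defines a connection metric $\hat\gamma$ on the associated $K_S$-bundle $\hat W$. By O'Neill's formula,
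\[\scal(\hat\gamma)=\scal(K_S)+s(\gamma),\qquad s(\gamma)\coloneqq\scal(h)-|A|^2,\]
where $A$ is the integrability tensor. We call $\gamma$ \emph{admissible} if $s(\gamma)>-1$. In this case $\hat\gamma$ has psc. For $\Lambda\ge1$, the geometry $\Lambda\gamma\coloneqq(\Lambda^2h,\nabla)$ satisfies
\[s(\Lambda\gamma)=\Lambda^{-2}\scal(h)-\Lambda^{-4}|A|^2\ge\Lambda^{-2}s(\gamma).\]
So scaling preserves admissibility, and any compact family of geometries becomes admissible for large $\Lambda$.

Let $\calA_S$ be obtained from $\calC^r(e_S;H_S)$ by equipping objects and morphisms with admissible geometries.

\begin{lem}\label{lem:flexible}
The functor $\calA_S\to\calC^r(e_S;H_S)$ is an equivalence.
\end{lem}

\begin{proof}
Every object has an admissible geometry. It remains to show that the space of admissible geometries on $W$ with given admissible boundary values is weakly contractible. Take a family parametrized by $S^m$, where $m\ge-1$, and extend it to a family of arbitrary geometries over $D^{m+1}$. Choose $\Lambda_0$ such that the extension becomes admissible after scaling by $\Lambda_0$.

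For $\Lambda\in[1,\Lambda_0]$, scale the original family by $\Lambda$, and restore the boundary values $(h_N,\nabla_N)$ by attaching cylinders $(dt^2+\mu_\Lambda(t)^2h_N,\nabla_N)$, where $\mu_\Lambda$ interpolates monotonically between $1$ and $\Lambda$. These are admissible if the cylinders are long and $\mu_\Lambda$ varies slowly. For $\Lambda=1$ we have only attached product cylinders, which is an equivalence. For $\Lambda=\Lambda_0$ the family extends over $D^{m+1}$.
\end{proof}

\begin{lem}\label{lem:rightstable}
If $(W,\gamma)$ is a morphism of $\calA_S$, then $\hat\gamma$ is right stable.
\end{lem}

\begin{proof}
Since $(W,N_1)$ is $2$-connected and $e_S\ge6$, the cobordism $W$ is built from $N_0$ by handles whose cores have codimension $q\ge3$ \cite{Wal71}. By Lemma~\ref{lem:flexible} we may assume that there is a single handle. By the same lemma, any two admissible geometries on $W$ differ by composition with equivalences of $\calA_S$. These give equivalences of $\calP$, which are stable. So it suffices to treat one admissible geometry on $W$.

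Choose a geometry $\gamma$ which, on a tubular neighborhood $Z\times D^q$ of the core $Z$, consists of the trivial connection and a metric $g_Z+g_{\mathrm{tor}}$. Let $C$ and $C^+$ be unions of a product collar of $N_0$ with a torpedo neighborhood of $Z$, such that $C\subset\inn C^+$. Let $W^+$ and $W^{++}$ be obtained from $W$ by attaching $N_1\times[0,1]$ and $N_1\times[0,2]$, and extend $\gamma$ cylindrically.

The complement of a regular neighborhood of $C$ in $W^{++}$ is a cylinder. Hence there is an isotopy $\phi_t$ of $W^{++}$, which is the identity near $C$ and near the boundary, such that
\[\phi_0=\mathrm{id},\qquad\phi_t(W^+)\subset W^+,\qquad\phi_1(W^+)\subset\inn C^+.\]
We lift it to the principal bundle. Let $\beta\colon W^{++}\to[0,1]$ be smooth, equal to $1$ near $W$ and supported in $W^+$. Choose $\Lambda$ such that
\[\gamma_{s,t}\coloneqq\Lambda\bigl((1-s\beta)\,\phi_t^*\gamma+s\beta\,\gamma\bigr)\]
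is admissible for all $s,t\in[0,1]$. We show that $\hat\gamma_{0,0}$ is right stable on $\hat W$.

Let $V$ be a cobordism starting at $\hat N_1$, with a fixed psc metric on its outgoing boundary. Let $\calX$ be the space of psc metrics on $\hat W^{++}\cup V$ with the given boundary values. For closed $Y\subset W^{++}$, let $\calX(Y)$ be the space of those metrics which agree with $\hat\gamma_{0,0}$ over a neighborhood of $Y$. We have to show that $\calX(W)\to\calX$ is an equivalence. Theorem~\ref{thm:chernysh}, applied to $(Z\times K_S)\times D^q$, shows that $\calX(C^+)\to\calX(C)\to\calX$ are equivalences. The map $\calX(W^+)\to\calX(W)$ is an equivalence too, since it attaches a cylinder.

If $\phi_t^*g$ agrees with $\hat\gamma_{0,t}$ over $W^+$, let $r_{s,t}(g)$ be the psc metric obtained by replacing it there by $\hat\gamma_{s,t}$. This is defined for $g\in\calX(C^+)$ and $t=1$, and for $g\in\calX(W^+)$ and all $t$. Consider
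\[\calX(W^+)\hookrightarrow\calX(C^+)\xrightarrow{\ r_{1,1}\ }\calX(W)\hookrightarrow\calX(C).\]
The composite of the first two maps is homotopic to the inclusion through $r_{1,t}$. The composite of the last two is homotopic to the inclusion through $r_{s,1}$, followed by $\phi_t^*$. So both composites are equivalences, and hence so are all three maps.
\end{proof}

\noindent For $\emptyset\neq S'\subset S$, a geometry $\gamma$ on $W$ induces a geometry $\gamma'$ on the associated $K_{S\setminus S'}$-bundle, with $\hat\gamma'=\hat\gamma$. It satisfies $s(\gamma')=s(\gamma)+\scal(K_{S\setminus S'})$, so it is admissible if $\gamma$ is. By Lemma~\ref{lem:rightstable}, the categories $\calA_S$ together with $\calA_\emptyset\coloneqq\calP^r$ form a cube of symmetric monoidal categories. It maps to the cube $\calC^r(e_S;H_S)$.

\subsection{The associated cube of spectra}
Let $f_i=\dim K_i\in\{4,8\}$, and let $\kappa_i\colon\Sigma^{f_i}(BH_i)_+\to\bM(f_i)$ be the Pontryagin--Thom class of the universal $K_i$-bundle. We define cubes
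\[\bZ_S=\Bigl(\bigwedge_{i\in S}\Sigma^{f_i}(BH_i)_+\Bigr)\wedge\bM(e_S),\qquad\bZ^\infty_S=\Bigl(\bigwedge_{i\in S}\Sigma^{f_i}(BH_i)_+\Bigr)\wedge\bM,\]
whose edges in direction $i$ multiply by $\kappa_i$. There is a map of cubes $\bZ\to\bZ^\infty$, and $\bZ^\infty$ is the smash product over $\bM$ of the module maps $\Sigma^{f_i}(BH_i)_+\wedge\bM\to\bM$.

We write $\tau$ for the connective cover $\tau_{\ge d}$. Note that $[\Sigma^dX_+,\tau\bY]=[\Sigma^dX_+,\bY]$ for every spectrum $\bY$. The \emph{total cofiber} $\tcof(\bY)$ of a cube $\bY$ is the cofiber of $\colim_{S\ne\emptyset}\bY_S\to\bY_\emptyset$. It can be computed by taking cofibers in one direction at a time.

\begin{prop}\label{prop:positive}
If $x\in[\Sigma^dX_+,\bM(d)]$ maps to zero in $[\Sigma^dX_+,\tcof(\tau\bZ)]$, then $x$ is positive.
\end{prop}

\begin{proof}
By Theorem~\ref{thm:categories}, the connective spectrum associated to $\Omega B\calC^r(e_S;H_S)$ is $\Sigma^{-d}\tau\bZ_S$. These identifications form an equivalence of cubes, because the Pontryagin--Thom construction is multiplicative.

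To see this explicitly, model $\Sigma^{-d}\bZ_S$ by the spectrum of $e_S$-dimensional, topologically closed submanifolds of Euclidean spaces with a $G$-structure and a map to $BH_S$ \cite{GRW10}. The classifying space of the cobordism category maps to it by scanning, and the Thom spectrum sits inside it as the affine planes with constant structure. Exhaust each $BH_i$ by compact manifolds, and embed the $K_i$-bundles over them fiberwise into Euclidean spaces, using separate coordinates for each $i$. Passing to total spaces is then defined on these spectra. It commutes with scanning, and the operations for different $i$ commute. They preserve the submanifolds whose map to $BH_S$ is constant, and these give an equivalent spectrum by the description in terms of affine planes. On such submanifolds the $i$-th operation is the cartesian product with a fiber of the universal $K_i$-bundle. This is multiplication by $\kappa_i$, since the product of affine planes is the Whitney sum pairing.

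Now let $\mathbf P$ be the connective spectrum associated to $\Omega B\calP^r$. By Lemma~\ref{lem:flexible}, the cube $\calA$ provides a factorization
\[\colim_{S\ne\emptyset}\tau\bZ_S\longrightarrow\Sigma^d\mathbf P\longrightarrow\tau\bM(d).\]
By assumption $x$ lifts to the left term, and hence to the middle one.
\end{proof}

\section{Classes of index zero are positive}\label{sec:homotopy}

\noindent Let $X$ be small for $d$ and let $k=\dim X$. We take $j=1$ if $X=S^k$, and $j=1+\lfloor\log_3d\rfloor$ otherwise. In both cases
\begin{equation}\label{eq:range}
d\ge k+8j+14.
\end{equation}

\begin{thm}\label{thm:positive}
Every $x\in[\Sigma^dX_+,\bM(d)]$ which maps to zero in $[\Sigma^dX_+,\bh]$ is positive.
\end{thm}

\noindent This follows from Proposition~\ref{prop:positive} together with Lemma~\ref{lem:stabilize} and Lemma~\ref{lem:vanish} below.

\subsection{Dividing by a manifold of Euler characteristic one}

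\begin{lem}\label{lem:euler}
For $e\ge14$, let $\mathbf T(e)$ be the cofiber of the map
\[\Sigma^8\bigl(\bM/\bM(e-8)\bigr)\longrightarrow\bM/\bM(e)\]
given by multiplication with $F$. Then $\pi_i\mathbf T(e)=0$ for $i<2e-5$.
\end{lem}

\begin{proof}
Filter the source by the spectra $\bM(m)$ and the target by $\bM(m+8)$. By the Thom isomorphism, the maps of filtration quotients are given in integral homology by
\[H_*\bigl(BG(m),BG(m-1)\bigr)\longrightarrow H_{*+8}\bigl(BG(m+8),BG(m+7)\bigr),\]
for $m\ge e-7$. They take the cross product with the image of $[F]$ in $H_8(BG(8))$ and push it forward along the Whitney sum.

The pair $(BG(m),BG(m-1))$ is the pair of disk and sphere bundle of $\gamma_m$. The Thom class of $\gamma_{m+8}$ pulls back to the product of the Euler class of $\gamma_8$ and the Thom class of $\gamma_m$. After capping with Thom classes, the above map therefore becomes $\pm\chi(F)=\pm1$ times the stabilization map
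\[H_{*-m}(BG(m))\longrightarrow H_{*-m}(BG(m+8)).\]
As $BG(m)\to BG(m+8)$ is $m$-connected, the $m$-th filtration quotient of $\mathbf T(e)$ has homology only in degrees at least $(m+8)+(m+1)\ge2e-5$. The claim follows from the Hurewicz theorem.
\end{proof}

\begin{lem}\label{lem:stabilize}
The map $[\Sigma^dX_+,\tcof(\tau\bZ)]\to[\Sigma^dX_+,\tcof(\tau\bZ^\infty)]$ is injective.
\end{lem}

\begin{proof}
Since $\bM/\bM(e)$ is $e$-connected, $\bZ_S\to\bZ_S^\infty$ is an isomorphism on homotopy groups in degrees below $d$. So its cofiber does not change if we apply $\tau$. Taking cofibers in direction $0$ first, we see that the cofiber of $\tcof(\tau\bZ)\to\tcof(\tau\bZ^\infty)$ is the total cofiber of a cube with vertices
\[\Sigma^{d-e_S}(BH_S)_+\wedge\mathbf T(e_S),\qquad S\subset\{1,\dots,j\}.\]
By Lemma~\ref{lem:euler} and \eqref{eq:range}, their homotopy groups vanish in degrees below $d+e_S-5\ge2d-8j-5>d+k+1$. Hence every map from $\Sigma^{d+1}X_+$ to this cofiber is null.
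\end{proof}

\subsection{Projective plane bundles}
Let $\Psi\colon\Sigma^{\dim K}BH_+\wedge\bM\to\bM$ be the edge of $\bZ^\infty$ in any direction $i\ge1$. On homotopy groups, it sends a manifold with a principal $H$-bundle to the total space of the associated $K$-bundle. We use the following known results.

\begin{thm}\label{thm:stolz}
\begin{enumerate}
\item The image of $\Psi$ on homotopy groups is the kernel of $u\colon\pi_*\bM\to\pi_*\bh$.
\item For $G=\Spin$ and every space $Y$, the image of $\Psi$ in $\bM_*(Y)_{(2)}$ is the kernel of $\bM_*(Y)_{(2)}\to ko_*(Y)_{(2)}$.
\end{enumerate}
\end{thm}

\noindent Part (i) is due to Stolz \cite{Sto92} and Kreck--Stolz \cite{KS93} for $G=\Spin$, and to F\"uhring \cite{Fuh22} for $G=\SO$. Part (ii) is \cite[Theorem B]{Sto94}. We include a proof of the oriented counterpart of (ii).

\begin{lem}\label{lem:oriented}
For $G=\SO$, the map $\tau_{\ge1}\bM_{(2)}\to\bM_{(2)}$ factors through $\Psi$.
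\end{lem}

\begin{proof}
Let $\mathfrak J$ be the ideal in the unoriented cobordism ring $\mathfrak N_*$ which consists of total spaces of $\cp2$-bundles with structure group $H$. We first determine $\mathfrak J$.

The subgroup $(\bbZ/2)^3\subset H$ generated by sign changes and conjugation has three fixed points. Write its cohomology as $\mathbb F_2[a,b,c]$. The weights at a fixed point are $y,y+c,y',y'+c$, where $\{y,y'\}$ runs through the two-element subsets of $\{a,b,a+b\}$. Put $\varphi(y)=y(y+c)$, which is additive in $y$, and put
\[\psi(y)=\varphi(y)\bigl(y^n+(y+c)^n\bigr)=y^{n+1}(y+c)+y(y+c)^{n+1}.\]
By the localization formula, the fiber integral of the $n$-th power sum of the vertical Stiefel--Whitney roots is
\[\frac{\psi(a)+\psi(b)+\psi(a+b)}{\varphi(a)\varphi(b)\varphi(a+b)}.\]
Assume that neither $n$ nor $n+1$ is a power of $2$. If $n$ is odd, then $y^{n+1}$ occurs in $\psi$. If $n$ is even and $2^r$ is the largest power of $2$ dividing it, then $y^{2^r+1}$ occurs in $\psi$. In both cases $\psi$ is not additive, so the fiber integral is nonzero. Hence $\mathfrak J$ contains a polynomial generator of $\mathfrak N_*$ of degree $n$.

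The remaining generators can be taken to be $\rp{2^r}$ with $r\ge1$. Their squares $[\cp{2^r}]$ lie in $\mathfrak J$ by Theorem~\ref{thm:stolz}\,(i). So $\mathfrak N_n/\mathfrak J_n$ is zero for odd $n$ and has at most two elements for even $n$. The number $w_1^n$ vanishes on $\mathfrak J_n$, because $w_1$ comes from the base, and it is nonzero on $\rp n$ for even $n$. Therefore $\mathfrak J_n$ is the kernel of $w_1^n$.

Let $\partial$ be the operation of taking the oriented submanifold dual to $w_1$. It satisfies $2\partial=0$, also in the bordism of any space. By Wall \cite{Wal60}, every torsion element of $\pi_*M\!\SO$ is of the form $\partial z$, where $z$ is represented by a manifold with $w_1^2=0$. Then $z\in\mathfrak J$ is represented by a bundle over some $N\to BH$, and $\partial z=\Psi(\partial[N\to BH])$. So every nonzero torsion element has order two and has a preimage of order two.

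Decompose $\pi_{\ge1}\bM_{(2)}$ into cyclic $\bbZ_{(2)}$-modules, and choose preimages of the generators which have the same orders. They define a map from a wedge $Y$ of spheres and Moore spectra to the source of $\Psi$. Using the ring map $H\bbZ_{(2)}\to M\!\SO_{(2)}$ \cite{Mah79}, we extend it to $H\bbZ_{(2)}\wedge Y$. The composite with $\Psi$ identifies this spectrum with $\tau_{\ge1}\bM_{(2)}$.
\end{proof}

\begin{lem}\label{lem:vanish}
If $x\in[\Sigma^dX_+,\bM]$ satisfies $u(x)=0$, then $x$ maps to zero in $[\Sigma^dX_+,\tcof(\tau\bZ^\infty)]$.
\end{lem}

\begin{proof}
The conclusion holds whenever $x$ lifts along $\Psi$. For $X=S^k$ we have $\Sigma^dX_+\simeq S^d\vee S^{d+k}$, so Theorem~\ref{thm:stolz}\,(i) applies. For general $X$ it suffices to argue after localizing at each prime $p$. For $p=2$, the class $x$ lifts along $\Psi$ by Theorem~\ref{thm:stolz}\,(ii) and Spanier--Whitehead duality, or by Lemma~\ref{lem:oriented}.

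Let $p$ be odd and put $R=\bM_{(p)}\simeq M\!\SO_{(p)}$. There is a map of $E_2$-rings $BP\to MU_{(p)}\to R$ \cite{CM15}, and $R_*$ is a polynomial algebra over $BP_*=\bbZ_{(p)}[v_1,v_2,\dots]$, where $|v_a|=2p^a-2$. We choose a sequence $\underline v$ of at most $j-1$ elements of $BP_*$ in the kernel of $u$, and a homogeneous $BP_*$-basis $\mathcal B_0\sqcup\mathcal B_1$ of $R_*$ with $u(\mathcal B_1)=0$, as follows.
\begin{itemize}[leftmargin=*]
\item For $G=\SO$, let $\underline v=(v_1,\dots,v_{j-1})$ and $\mathcal B_0=\{1\}$.
\item For $G=\Spin$, we have $\pi_*ko_{(p)}=\bbZ_{(p)}[\omega]$, where $\omega$ is the image of a generator $y\in R_4$. The formal group law of the $\hat A$-genus has height one, so $u(v_1)$ is a unit multiple of $\omega^{(p-1)/2}$. After subtracting multiples of powers of $v_1$, we may assume that $u(v_a)=0$ for $a\ge2$. Let $\underline v=(v_2,\dots,v_{j-1})$ and $\mathcal B_0=\{y^s:0\le s<(p-1)/2\}$. Extend $\mathcal B_0$ to a basis, and subtract from each new basis element a multiple of some $v_1^my^s$ so that it lies in the kernel of $u$.
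\end{itemize}
Let $\ell=BP/\underline v$ and $R'=R/\underline v=R\wedge_{BP}\ell$. Then
\[R'\simeq R'_0\vee R'_1,\qquad R'_i=\bigvee_{z\in\mathcal B_i}\Sigma^{|z|}\ell,\]
where the summand indexed by $z$ is included by $\ell\to R'$, followed by multiplication with $z$. As $u(\underline v)=0$, the map $u$ extends to a map of $R$-modules $u'\colon R'\to\bh_{(p)}$. It is null on $R_1'$. By our choices, its restriction to $R_0'$ is surjective on homotopy groups, and bijective in degrees below $|v_j|$. Since $3^j>d$, we have $|v_j|\ge2d>d+k$. Hence $R_0'\to\bh_{(p)}$ is injective on $[\Sigma^dX_+,-]$.

It follows that the image of $x$ in $R'$ has trivial $R_0'$-component. So it lifts along $V\wedge_RR'\to R'$, where $V=\bigvee_{z\in\mathcal B_1}\Sigma^{|z|}R$ and $V\to R$ is given by multiplication with the elements $z$.

Let $\bY$ be the cube obtained by smashing together, over $R$, the map $V\to R$ and the maps $\Sigma^{|v|}R\to R$ for $v\in\underline v$. The sequence $\underline v$ is regular on $R_*$ and on $V_*$, and $\tau$ preserves cofiber sequences which are short exact on homotopy groups. Therefore $\tcof(\tau\bY)$ is the cofiber of $\tau(V\wedge_RR')\to\tau R'$, and $x$ vanishes in it.

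Finally, each of the at most $j$ maps defining $\bY$ has a free $R$-module as its source and sends a basis into the kernel of $u$. By Theorem~\ref{thm:stolz}\,(i), it factors through $\Psi$ as a module map. So $\bY$ maps to a face of $\bZ^\infty_{(p)}$ by a map which is the identity on the terminal vertex $R$. Thus $x$ vanishes in $\tcof(\tau\bZ^\infty)_{(p)}$.
\end{proof}

\section{Application to \texorpdfstring{$\Rp(E)$}{the bundle of psc metrics} and the orbit map}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Clearly (c) implies (b). In the $\Spin$ case, (b) implies (a), because the fiberwise Dirac operators are invertible by the Lichnerowicz formula.

We claim that $u[E]=0$ in the situation of (a) and in the situation of (ii). For $G=\Spin$ we have $[\Sigma^dX_+,ko]=KO^{-d}(X)$, and $u[E]=\ind(E)$ by the family index theorem \cite{AS71}. For $G=\SO$ the group $[\Sigma^dX_+,H\bbZ]$ is zero.

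Let $M_0$ be the manifold from Proposition~\ref{prop:criterion}. As it is nullbordant, $[E]-[X\times M_0]$ also lies in the kernel of $u$. This class is positive by Theorem~\ref{thm:positive}, and Proposition~\ref{prop:criterion} gives (c).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:orbit}]
Up to inversion, $(\sigma_g)_*\xi$ is the image of $[\mathrm{id}]\in\pi_k(S^k)$ under the boundary map of the fibration $\Rp(E_\xi)\to S^k$ at the base point $g$. So it is trivial if the fibration is fiber homotopy trivial. Conversely, if it is trivial, then the fibration has a section. Part (ii) now follows from Theorem~\ref{thm:main}\,(ii).

In part (i), the fixed disk determines a $\Spin$-structure on $T_vE_\xi$. With the bounding $\Spin$-structure on $S^k$, we have
\[\ind(E_\xi)=\bigl(\alpha(M),\alpha(E_\xi)\bigr)\in KO^{-d}(S^k)=KO_d\oplus KO_{d+k}.\]
Here $\alpha(M)=0$, since $M$ has a psc metric. By Theorem~\ref{thm:main}\,(i), the element $(\sigma_g)_*\xi$ is trivial if and only if $\alpha(E_\xi)=0$. The claim follows because $\xi\mapsto\alpha(E_\xi)$ is a homomorphism.
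\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:isotopy}]
Isotopic psc metrics are concordant. A concordance from $g$ to $f^*g$ closes up to a psc metric on $T_f$, so (ii) implies (iii). Finally, $f$ is isotopic to an element of $\Diff(M,D)$, so (iii) implies (i) by Corollary~\ref{cor:orbit} with $k=1$.
\end{proof}

\begin{thebibliography}{GMTW09}

\bibitem[AS71]{AS71} M.~F. Atiyah and I.~M. Singer, \emph{The index of elliptic operators.~V}, Ann. of Math. 93 (1971).

\bibitem[BERW17]{BERW17} B.~Botvinnik, J.~Ebert and O.~Randal-Williams, \emph{Infinite loop spaces and positive scalar curvature}, Invent. Math. 209 (2017).

\bibitem[CM15]{CM15} S.~G. Chadwick and M.~A. Mandell, \emph{$E_n$ genera}, Geom. Topol. 19 (2015).

\bibitem[Che04]{Che04} V.~Chernysh, \emph{On the homotopy type of the space $\Rp(M)$}, arXiv:math/0405235.

\bibitem[CSS18]{CSS18} D.~Crowley, T.~Schick and W.~Steimle, \emph{The Gromoll filtration, Toda brackets and positive scalar curvature}, J. Topol. 11 (2018).

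\bibitem[EF21]{EF21} J.~Ebert and G.~Frenck, \emph{The Gromov--Lawson--Chernysh surgery theorem}, Bol. Soc. Mat. Mex. 27 (2021).

\bibitem[ERW19]{ERW19} J.~Ebert and O.~Randal-Williams, \emph{Infinite loop spaces and positive scalar curvature in the presence of a fundamental group}, Geom. Topol. 23 (2019).

\bibitem[ERW22]{ERW22} J.~Ebert and O.~Randal-Williams, \emph{The positive scalar curvature cobordism category}, Duke Math. J. 171 (2022).

\bibitem[EW24]{EW24} J.~Ebert and M.~Wiemeler, \emph{On the homotopy type of the space of metrics of positive scalar curvature}, J. Eur. Math. Soc. 26 (2024).

\bibitem[Fre21]{Fre21} G.~Frenck, \emph{Characteristic numbers of manifold bundles over spheres and positive curvature via block bundles}, with an appendix with J.~Reinhold, arXiv:2109.10306.

\bibitem[Fre22]{Fre22} G.~Frenck, \emph{The action of the mapping class group on metrics of positive scalar curvature}, Math. Ann. 382 (2022).

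\bibitem[F\"uh13]{Fuh13} S.~F\"uhring, \emph{A smooth variant of Baas--Sullivan theory and positive scalar curvature}, Math. Z. 274 (2013).

\bibitem[F\"uh22]{Fuh22} S.~F\"uhring, \emph{Bordism and projective space bundles}, Homology Homotopy Appl. 24 (2022).

\bibitem[GMTW09]{GMTW09} S.~Galatius, I.~Madsen, U.~Tillmann and M.~Weiss, \emph{The homotopy type of the cobordism category}, Acta Math. 202 (2009).

\bibitem[GRW10]{GRW10} S.~Galatius and O.~Randal-Williams, \emph{Monoids of moduli spaces of manifolds}, Geom. Topol. 14 (2010).

\bibitem[GRW14]{GRW14} S.~Galatius and O.~Randal-Williams, \emph{Stable moduli spaces of high-dimensional manifolds}, Acta Math. 212 (2014).

\bibitem[GL80]{GL80} M.~Gromov and H.~B. Lawson, \emph{The classification of simply connected manifolds of positive scalar curvature}, Ann. of Math. 111 (1980).

\bibitem[HSS14]{HSS14} B.~Hanke, T.~Schick and W.~Steimle, \emph{The space of metrics of positive scalar curvature}, Publ. Math. IH\'ES 120 (2014).

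\bibitem[Hit74]{Hit74} N.~Hitchin, \emph{Harmonic spinors}, Adv. Math. 14 (1974).

\bibitem[Joa04]{Joa04} M.~Joachim, \emph{Higher coherences for equivariant $K$-theory}, in: Structured ring spectra, London Math. Soc. Lecture Note Ser. 315 (2004).

\bibitem[KKRW21]{KKRW21} M.~Krannich, A.~Kupers and O.~Randal-Williams, \emph{An $\hp2$-bundle over $S^4$ with nontrivial $\hat A$-genus}, C. R. Math. Acad. Sci. Paris 359 (2021).

\bibitem[KS93]{KS93} M.~Kreck and S.~Stolz, \emph{$\hp2$-bundles and elliptic homology}, Acta Math. 171 (1993).

\bibitem[Li26]{Li26} Y.~Li, \emph{Cayley plane bundles, fibrewise positive scalar curvature, and the Witten genus}, arXiv:2611.37920.

\bibitem[Lur17]{Lur17} J.~Lurie, \emph{Higher Algebra}, 2017.

\bibitem[Mah79]{Mah79} M.~Mahowald, \emph{Ring spectra which are Thom complexes}, Duke Math. J. 46 (1979).

\bibitem[Ngu17]{Ngu17} H.~K. Nguyen, \emph{On the infinite loop space structure of the cobordism category}, Algebr. Geom. Topol. 17 (2017).

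\bibitem[Sto92]{Sto92} S.~Stolz, \emph{Simply connected manifolds of positive scalar curvature}, Ann. of Math. 136 (1992).

\bibitem[Sto94]{Sto94} S.~Stolz, \emph{Splitting certain $M\!\Spin$-module spectra}, Topology 33 (1994).

\bibitem[Wal60]{Wal60} C.~T.~C. Wall, \emph{Determination of the cobordism ring}, Ann. of Math. 72 (1960).

\bibitem[Wal71]{Wal71} C.~T.~C. Wall, \emph{Geometrical connectivity.~I}, J. London Math. Soc. 3 (1971).

\bibitem[Wal13]{Wal13} M.~Walsh, \emph{Cobordism invariance of the homotopy type of the space of positive scalar curvature metrics}, Proc. Amer. Math. Soc. 141 (2013).

\end{thebibliography}

\end{document}
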